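\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label={$(\mathrm{\roman*})$}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hL}{\widehat{L}}

\title{Scott modules and the source algebras\\
of the unipotent blocks of finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent Abstract.
We consider the groups $GL_n(q)$ in a characteristic $p$ not dividing $q$.
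We prove that the source algebras of their unipotent blocks depend only on $n$
and on the closed subgroup of $\mathbb{Z}_p^{\times}$ generated by $q$.
There is no restriction on $p$, on $n$, or on the defect groups.
For the principal blocks the equivalence is induced by a Scott module,
and it descends to $SL_n$, $PGL_n$ and $PSL_n$.
It follows that, for fixed $n$, the source algebra of the principal block of $GL_n(q)$
is determined by its fusion system.
We deduce these results from a criterion for arbitrary finite groups,
which produces a splendid Morita equivalence from a pair of permutation representations.

\section{Introduction}

The usual construction of a Morita equivalence between the principal $p$-blocks
of two finite groups has two steps.
Equivalences for the centralizers of $p$-subgroups are first glued
to a stable equivalence of Morita type, following Brou\'e \cite{Br94}.
One then checks that simple modules go to simple modules
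and applies a theorem of Linckelmann \cite{Li96}.
Kunugi and Suzuki \cite{KS} extended both steps to groups
with a common central $p$-subgroup.
The bimodule used is a Scott module, so the resulting equivalence is splendid.
It identifies the source algebras, and with them the vertices and sources of modules
and the blocks of centralizers.

The main application has been to families of groups of Lie type of small rank
in which the size $q$ of the field varies.
For linear groups, see \cite{Ku,KM} when $p=3$ and \cite{KL,KL2,KLS,KS2} when $p=2$.
However, both steps become difficult in large rank.
The first needs the Brauer indecomposability of a Scott module,
which has been checked from the structure of the particular Sylow subgroup
(see \cite{IK,KL}).
The second needs information on the simple modules,
whose dimensions are unknown for $GL_n(q)$ in general.

Several results suggest what should hold in arbitrary rank.
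Broto, M{\o}ller and Oliver \cite{BMO} showed that the fusion system of a group of Lie type
depends on $q$ only through the closed subgroup of $\mathbb{Z}_p^\times$ that $q$ generates.
Brundan and Kleshchev \cite{BK} proved a corresponding independence of $q$
for Hecke algebras of type $A$ over fields.
Puig \cite{Pu90} determined the source algebra of the principal block
when $p$ divides $q-1$ but not the order of the Weyl group.
For $GL_n(q)$ and abelian defect groups,
Chuang and Rouquier \cite{CR} constructed splendid derived equivalences.
Recently, Eteve \cite{Et} constructed a category interpolating
the derived categories of unipotent representations,
and a proof of Donovan's finiteness conjecture has been announced \cite{OA}.
To our knowledge, no earlier result identifies the source algebras
for different $q$ in arbitrary rank and defect.
We do this for the general linear groups:

\begin{theorem}\label{main}
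Let $k$ be an algebraically closed field of characteristic $p>0$.
Let $q$ and $q'$ be prime powers, prime to $p$,
that generate the same closed subgroup of $\mathbb{Z}_p^\times$.
Then $G=GL_n(q)$ and $G'=GL_n(q')$ have a common Sylow $p$-subgroup $P$
with the same fusion system, and the following hold:
\begin{enumerate}
\item There is a $\Delta P$-projective $p$-permutation $k[G\times G']$-module
that induces a Morita equivalence between the sums of the unipotent blocks of $kG$ and $kG'$.
It preserves the labels of the simple modules by partitions,
and it sends the permutation module on the flags of any given type
to the permutation module on the flags of the same type.
\item The Scott module $S(G\times G',\Delta P)$ is Brauer indecomposable
and induces a Morita equivalence between the principal blocks.
\end{enumerate}
In particular, corresponding unipotent blocks have isomorphic source algebras.
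\end{theorem}

For odd $p$, the hypothesis says that $q$ and $q'$ have the same order $e$ modulo $p$,
and that $q^e-1$ and $q'^e-1$ have the same $p$-part.
For $p=2$, it says that $q\equiv q'\equiv\varepsilon \pmod 4$ for some $\varepsilon=\pm1$,
and that $q-\varepsilon$ and $q'-\varepsilon$ have the same $2$-part.
Since $p$-permutation modules lift, the equivalences also hold
over a complete discrete valuation ring with residue field $k$.
The hypothesis cannot be weakened:

\begin{corollary}\label{cor}
Let $q$ and $q'$ be prime powers prime to $p$.
Suppose that $n\geq2$ and that $p$ divides $|GL_n(q)|$.
Then the following are equivalent:
\begin{enumerate}
\item $q$ and $q'$ generate the same closed subgroup of $\mathbb{Z}_p^\times$.
\item The principal blocks of $GL_n(q)$ and $GL_n(q')$ are splendidly Morita equivalent.
\item The $p$-fusion systems of $GL_n(q)$ and $GL_n(q')$ are isomorphic.
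\end{enumerate}
These conditions imply that $(\mathrm{ii})$ also holds
with $SL_n$, $PGL_n$ or $PSL_n$ in place of $GL_n$.
\end{corollary}

We obtain Theorem \ref{main} from a result on arbitrary finite groups.
Let $P$ be a Sylow $p$-subgroup of $G$ and $\Omega$ a finite $G$-set.
For $Q\leq P$, let $T_\Omega(Q)$ be the set of $C_G(Q)$-orbits
on the fixed point set $\Omega^Q$.
If $Q^g\leq R\leq P$, then $\omega\mapsto\omega g^{-1}$ induces a map
$T_\Omega(R)\to T_\Omega(Q)$.
This makes $T_\Omega$ a contravariant functor on the fusion system $\cF_P(G)$.
Let $X_\alpha$ denote the permutation module on the orbit $\alpha\in T_\Omega(Q)$.

\begin{theorem}\label{criterion}
Let $G$ and $G'$ be finite groups with a common Sylow $p$-subgroup $P$
and the same fusion system $\cF$ on $P$.
Let $\Omega$ be a nonempty finite $G$-set and $u$ a central idempotent of $kG$
acting as the identity on $k\Omega$.
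Put $B_Q=kC_G(Q)\Br_Q(u)$ for $Q\leq P$.
Let $\Omega'$, $u'$ and $B'_Q$ be data of the same kind for $G'$.
Assume the following:
\begin{enumerate}[label={$(\mathrm{\alph*})$}]
\item There are isomorphisms $T_\Omega\cong T_{\Omega'}$ and
$T_{\Omega\times\Omega}\cong T_{\Omega'\times\Omega'}$ of functors on $\cF$,
compatible with the two projections. We use them as identifications.
\item There are subsets $\Lambda_Q\subseteq T_\Omega(Q)$ and functions
$\hgt:\Lambda_Q\to\mathbb{Z}_{\geq0}$, preserved by the isomorphisms in $\cF$,
with the following property.
The simple $B_Q$-modules $L_\lambda$ are indexed by $\Lambda_Q$,
the module $L_\lambda$ occurs once as a composition factor of $X_\lambda$,
and every other composition factor is some $L_\mu$ with $\hgt(\mu)<\hgt(\lambda)$.
The same holds for the simple $B'_Q$-modules $L'_\lambda$ and the modules $X'_\lambda$.
\end{enumerate}
Then there is a $\Delta P$-projective $p$-permutation $k[G\times G']$-module $M$ such that,
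for every $Q\leq P$, the Brauer construction $M(\Delta Q)$
induces a Morita equivalence between $B_Q$ and $B'_Q$
sending each $L_\lambda$ to $L'_\lambda$ and each $X_\alpha$ to $X'_\alpha$.
The summand of $M$ belonging to the principal blocks is $S(G\times G',\Delta P)$,
and it is Brauer indecomposable.
\end{theorem}

No local equivalence, Brauer indecomposability or equality of decomposition numbers is assumed.
We prove all three together, by downward induction on $Q$.
The local data determine the image of $X_\lambda$ up to projective summands,
and we control these summands by counting orbits on $\Omega\times\Omega$.
We then remove the composition factors of smaller height.
This last step is a functorial form of the stripping-off method
of \cite[Lemma A.1]{KMN}, which is used for $PSL_2(q)$ and $PGL_2(q)$ in \cite{KL}.
We do not treat the other Lie types,
where the permutation modules on flags are too few to give (b).

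The sections are arranged as follows.
Section 2 collects facts on $p$-permutation modules.
In Section 3 we study the functors between normalizers that come from Brauer constructions.
Section 4 contains the proof of Theorem \ref{criterion},
and Section 5 those of Theorem \ref{main} and Corollary \ref{cor}.
Section 6 gives two examples.

\section{Notation and preliminaries}

The field $k$ is algebraically closed of characteristic $p>0$.
Groups are finite, modules are finitely generated right modules,
and $\otimes$ means $\otimes_k$.
We write $U\sim V$ if $U\oplus\Pi_1\cong V\oplus\Pi_2$
for some projective modules $\Pi_1$ and $\Pi_2$.
If $C\unlhd\Gamma$ and $Y$ is a $k\Gamma$-module,
then $Y_C$ denotes the $k[\Gamma/C]$-module of coinvariants.
When $Y$ is projective over $C$, the trace map identifies $Y_C$ with the fixed points $Y^C$.

A $k[G\times G']$-module $M$ is a bimodule via $gmg'=m(g^{-1},g')$,
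so that $U\otimes_{kG}M=(U\otimes M)_{G\times1}$.
A Morita equivalence between blocks is \emph{splendid}
if it is induced by a $p$-permutation module.
Splendidly Morita equivalent blocks have isomorphic source algebras
and isomorphic fusion systems \cite[Theorems 9.7.4 and 9.11.2]{Li18}.
The Scott module with vertex $R$ is written $S(\Gamma,R)$.
A $k\Gamma$-module $Y$ is \emph{Brauer indecomposable} if,
for every $p$-subgroup $R$, the Brauer construction $Y(R)$
is zero or indecomposable over $RC_\Gamma(R)$.

\begin{lemma}\label{pperm}
\textnormal{(see \cite{Br85} and \cite[Chapter 5]{Li18})}
Let $Y$ and $Y_1$ be $p$-permutation $k\Gamma$-modules and $R$ a $p$-subgroup of $\Gamma$.
\begin{enumerate}
\item $Y(R)$ is a $p$-permutation $k[N_\Gamma(R)/R]$-module,
isomorphic to a summand of $Y{\downarrow}_{N_\Gamma(R)}$.
It is nonzero exactly when $R$ lies in a vertex of a summand of $Y$.
The construction commutes with tensor products and duals,
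and $Y(R)(S/R)\cong Y(S)$ for $p$-subgroups $R\unlhd S$.
A central idempotent $u$ acts on $Y(R)$ as $\Br_R(u)$.
For a $\Gamma$-set $\Xi$ we have $(k\Xi)(R)=k\Xi^R$.
\item The map $Y\mapsto Y(R)$ is a bijection from the isomorphism classes of
indecomposable $p$-permutation modules with vertex $R$
to those of indecomposable projective $k[N_\Gamma(R)/R]$-modules.
If $Y$ is indecomposable and $R$ is not a vertex of $Y$,
then $Y(R)$ has no nonzero projective summand.
\item If $Y(R)\cong Y_1(R)$ as $kN_\Gamma(R)$-modules for all $R\neq1$, then $Y\sim Y_1$.
\end{enumerate}
\end{lemma}

The last assertion of (ii) is the Burry--Carlson--Puig theorem, and (iii) follows from (ii).
The next lemma is the equivariant form of the formula
for the Brauer construction of a tensor product in \cite[Section 4]{Ri}.

\begin{lemma}\label{coinv}
Let $C\unlhd\Gamma$, and let $Y$ be a $p$-permutation $k\Gamma$-module that is projective over $C$.
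Then $Y_C$ is a $p$-permutation module.
For a $p$-subgroup $S$ of $\Gamma/C$, the map $Y\to Y_C$ induces an isomorphism
\[
\bigoplus_R Y(R)_{C_C(R)}\longrightarrow Y_C(S),
\]
where $R$ runs over the $C$-conjugacy classes of subgroups of $\Gamma$
that map isomorphically onto $S$.
On the summand indexed by $R$, this map commutes with $N_\Gamma(R)$.
\end{lemma}
\begin{proof}
The vertices of the summands of $Y$ meet $C$ trivially.
Hence $Y$ is a summand of $k\Xi$ for a $\Gamma$-set $\Xi$ on which $C$ acts freely.
The map is natural in $Y$, so we may take $Y=k\Xi$, and we may assume that $\Gamma/C=S$.
The right-hand side then has as a basis the $\Gamma$-stable $C$-orbits in $\Xi$.
The point stabilizers in such an orbit form one $C$-class of complements of $C$.
The points with a given stabilizer $R$ form one orbit of $N_C(R)=C_C(R)$.
This gives a bijection between bases of the two sides.
\end{proof}

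Let $C\unlhd H$, and let $\cS$ be an $H$-stable set of simple $kC$-modules.
An \emph{$\cS$-module} is a module whose composition factors over $C$ all lie in $\cS$.
For a $kH$-module $U$, let $U_1$ be the smallest $kC$-submodule
such that $U/U_1$ is an $\cS$-module.
Let $U_0$ be the largest $\cS$-submodule of $U_1$.
Both are $H$-stable, so we obtain a $kH$-module
\[
h(U)=U_1/U_0 .
\]
This construction commutes with direct sums, and $h(U)=0$ exactly when $U$ is an $\cS$-module.
Over $C$, neither the top nor the socle of $h(U)$ has a constituent in $\cS$.
Hence, if $U$ has exactly one composition factor $L$ over $C$ outside $\cS$,
counted with multiplicity, then $h(U){\downarrow}_C\cong L$.

\section{Functors given by Brauer constructions}\label{sec-functors}

In this section $G$ and $G'$ have a common Sylow $p$-subgroup $P$
and the same fusion system $\cF$ on it,
and $M$ is a $\Delta P$-projective $p$-permutation $k[G\times G']$-module.
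We use the equality of fusion systems in the following form,
and also with $G$ and $G'$ interchanged.
\begin{equation}\label{graph}
\parbox{0.85\textwidth}{If $R\leq P$ and $\varphi:R\to G$ is a homomorphism such that
$\{(\varphi(x),x)\mid x\in R\}$ is conjugate in $G\times G'$ to a subgroup of $\Delta P$,
then $\varphi$ is conjugation by an element of $G$.}
\end{equation}
Indeed, $\varphi(x)^g=x^{g'}\in P$ for some $(g,g')$ and all $x\in R$,
and the map $x\mapsto x^{g'}$ is also induced by an element of $G$.

For $Q\leq P$, put $C_Q=C_G(Q)$, $N_Q=N_G(Q)$, $A_Q=\mathrm{Aut}_\cF(Q)$
and $D_Q=N_{G\times G'}(\Delta Q)$.
A prime denotes the corresponding object for $G'$.
Fix $Q$, and abbreviate $C=C_Q$ and $C'=C'_Q$.
We regard $C$ and $C'$ as normal subgroups of $D_Q$ and of $D_Q/\Delta Q$.
Let $\mathrm{Inn}(Q)\leq A\leq A_Q$,
and let $H$, $H'$ and $D$ be the preimages of $A$ in $N_Q$, $N'_Q$ and $D_Q$.
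Thus $D/C\cong H'$ and $D/C'\cong H$.

Let $W$ be a direct summand of the $kD_Q$-module $M(\Delta Q)$.
It is projective over $C$ and over $C'$.
For a $k[H/Q]$-module $U$ and a $k[H'/Q]$-module $U'$, define
\[
F_W(U)=(U\otimes W)_C\cong\Hom_C(U^*,W),\qquad
F_W^*(U')=(U'\otimes W^*)_{C'}\cong\Hom_{C'}(W,U'),
\]
where $D$ acts diagonally on the tensor products.
These are modules for $H'/Q$ and $H/Q$, respectively.
The two functors are exact.
Each is left and right adjoint to the other, since
\[
\Hom_{H'}(F_W(U),U')\cong\Hom_D(U\otimes W,U')\cong\Hom_H(U,F^*_W(U')),
\]
and similarly with $G$ and $G'$ interchanged.
Hence they preserve projective modules.
They commute with restriction and induction as $A$ varies,
and with tensoring by $k[A/\mathrm{Inn}(Q)]$-modules.
Over $C$ and $C'$ they are the biadjoint functors $-\otimes_{kC}W$ and $-\otimes_{kC'}W^*$.
For $W=M(\Delta Q)$ we write $F$ and $F^*$, or $F_Q$ and $F_Q^*$.

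\begin{lemma}\label{strip}
Let $\cS$ be an $H$-stable set of simple $kC$-modules
and $\cS'$ an $H'$-stable set of simple $kC'$-modules.
Suppose that $F$ maps $\cS$ into $\cS'$ and that $F^*$ maps $\cS'$ into $\cS$.
Then $F(h(U))\cong h(F(U))$ for every $k[H/Q]$-module $U$.
\end{lemma}
\begin{proof}
By exactness, $F(U)/F(U_1)$ and $F(U_0)$ are $\cS'$-modules.
For $S'\in\cS'$, adjunction gives
\[
\Hom_{C'}(F(U_1),S')\cong\Hom_C(U_1,F^*(S'))=0
\]
and
\[
\Hom_{C'}(S',F(U_1/U_0))\cong\Hom_C(F^*(S'),U_1/U_0)=0.
\]
Hence $F(U_1)$ and $F(U_0)$ are the submodules of $F(U)$ that define $h(F(U))$.
\end{proof}

The following is a version for normalizers of
\cite[Proposition 2.3]{Li96} and \cite[Proposition 4.4]{KS}.

\begin{lemma}\label{noproj}
Suppose that $W$ has no nonzero projective summand as a $k[D_Q/\Delta Q]$-module.
Let $L$ be a simple $kC$-module whose inertia group in $N_Q$ is $H$,
and let $\hL$ be a $k[H/Q]$-module extending $L$.
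Then the $k[H'/Q]$-module $F_W(\hL)$ has no nonzero projective summand.
\end{lemma}
\begin{proof}
Put $\Gamma=D_Q/\Delta Q$ and $\Gamma_0=D/\Delta Q$.
The evaluation map $\hL^*\otimes\Hom_C(\hL^*,W)\to W$ is an injective $k\Gamma_0$-homomorphism.
Its image is the $L^*$-homogeneous component of the socle of $W{\downarrow}_C$.
Since $\Gamma_0$ is the inertia group of $L^*$,
the module $(\hL^*\otimes F_W(\hL)){\uparrow}^{\Gamma}$ embeds in $W$.

Suppose that $F_W(\hL)$ has a nonzero summand $\Pi$
that is projective over $\Gamma_0/C\cong H'/Q$.
Then $U=(\hL^*\otimes\Pi){\uparrow}^\Gamma$ is a nonzero relatively $C$-projective submodule of $W$.
By Higman's criterion, the inclusion $U\to W$ is the relative trace of a $kC$-homomorphism.
As $W$ is projective over $C$, the inclusion factors through a projective $k\Gamma$-module.
It therefore extends to an injective hull of $U$, and the extension is injective.
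This injective hull is a nonzero projective summand of $W$, a contradiction.
\end{proof}

\begin{lemma}\label{local}
Let $Q\unlhd R\leq P$ with $R\leq H$, and let $X$ be a $p$-permutation $k[H/Q]$-module.
Then $F_Q(X)$ is a $p$-permutation module, and
\[
(F_Q(X))(R/Q)\cong F_R(X(R/Q))
\]
as $kN_{H'}(R)$-modules.
\end{lemma}
\begin{proof}
The groups $N_H(R)$ and $N_{H'}(R)$ are the preimages of the same subgroup of $A_R$,
so the right-hand side is defined.
Apply Lemma \ref{coinv} to $C\unlhd D/\Delta Q$ and $Y=X\otimes M(\Delta Q)$.
A subgroup mapping isomorphically onto $R/Q$ has the form $R_1/\Delta Q$,
where $R_1=\{(\varphi(x),x)\mid x\in R\}$ and $\varphi$ is the identity on $Q$.
If it contributes, then $M(R_1)\neq0$.
By \eqref{graph}, $\varphi$ is then conjugation by an element of $G$,
and this element lies in $C$.
Thus only $\Delta R/\Delta Q$ contributes.
Its centralizer in $C$ is $C_R$,
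and $Y(\Delta R/\Delta Q)\cong X(R/Q)\otimes M(\Delta R)$.
Finally, $N_D(\Delta R)$ maps onto $N_{H'}(R)$.
\end{proof}

We also need Brou\'e's gluing argument \cite{Br94} at the level of $Q$.
For central $Q$, compare \cite[Theorem 1.1]{KS}.

\begin{lemma}\label{stable}
Let $u$ and $u'$ be central idempotents with $M=uMu'$,
and define $B_R$ and $B'_R$ as in Theorem \ref{criterion}.
Suppose that $M(\Delta R)$ induces a Morita equivalence between $B_R$ and $B'_R$
whenever $R\leq P$ and $|R|>|Q|$.
Let $U$ be an indecomposable $k[H/Q]$-module on which $\Br_Q(u)$ acts as the identity.
Then a decomposition of $F(U)$ into indecomposable $k[H'/Q]$-modules
has at most one nonprojective term.
\end{lemma}
\begin{proof}
Put $Y=M\otimes_{kG'}M^*=(M\otimes M^*)_{G'}$,
and apply Lemma \ref{coinv} to $G'\unlhd G\times G'\times G$.
If $Y(S)\neq0$, then $S$ is the image of a subgroup
whose projections to $G\times G'$ and $G'\times G$ are conjugate into $\Delta P$.
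By \eqref{graph}, $S$ is conjugate to $\Delta R$ for some $R\leq P$.
Again by \eqref{graph}, only the diagonal copy of $R$ contributes to $Y(\Delta R)$.
Hence
\[
Y(\Delta R)\cong (M(\Delta R)\otimes M(\Delta R)^*)_{C'_R}\cong\End_{C'_R}(M(\Delta R))
\]
as $kN_{G\times G}(\Delta R)$-modules.
The left action of $B_R$ gives a homomorphism from $B_R=(kGu)(\Delta R)$ to this module.
It commutes with $N_{G\times G}(\Delta R)$, and it is bijective if $|R|>|Q|$.
Since $kGu$ is also $\Delta P$-projective,
we have $Y(S)\cong(kGu)(S)$ for every $p$-subgroup $S$ with $|S|>|Q|$.
By Lemma \ref{pperm}, it follows that $Y(\Delta Q)\sim B_Q$
as modules for $N_{G\times G}(\Delta Q)/\Delta Q$.

Now $F^*F(U)\cong(U\otimes Y(\Delta Q))_C$ and $(U\otimes B_Q)_C\cong U$.
Moreover, $(U\otimes\Pi)_C$ is projective over $H/Q$
whenever $\Pi$ is projective over $N_{G\times G}(\Delta Q)/\Delta Q$.
Thus $F^*F(U)\sim U$.
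In the same way, $FF^*(V)\sim V$ for every summand $V$ of $F(U)$.
If $F(U)=V_1\oplus V_2$, then one of the modules $F^*(V_i)$ is projective.
So $FF^*(V_i)$ is projective, and hence so is $V_i$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

We keep the hypotheses of Theorem \ref{criterion} and the notation of Section \ref{sec-functors}.
We first construct $M$.

For $\alpha\in T_\Omega(Q)$, let $N_\alpha$, $N'_\alpha$ and $D_\alpha$
be the preimages in $N_Q$, $N'_Q$ and $D_Q$ of the stabilizer of $\alpha$ in $A_Q$.
Then $X_\alpha$ is a $k[N_\alpha/Q]$-module on which $\Br_Q(u)$ acts as the identity.
Put $\cS_t=\{L_\mu\mid\mu\in\Lambda_Q,\ \hgt(\mu)<t\}$.
Conjugation in $G$ permutes the modules $X_\lambda$
according to the action of $\cF$ on the labels.
By (b) and induction on the height, it permutes the modules $L_\lambda$ in the same way.
Hence $\cS_t$ is $N_Q$-stable, and $N_\lambda$ is the inertia group of $L_\lambda$.
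Let $h_t$ be the construction $h$ for the set $\cS_t$.
Then
\[
\hL_\lambda=h_{\hgt(\lambda)}(X_\lambda)
\]
is a $k[N_\lambda/Q]$-module extending $L_\lambda$.
We define $\cS'_t$ and $\hL'_\lambda$ likewise.

Call the pair $(Q,\lambda)$ \emph{projective} if $\hL_\lambda$ and $\hL'_\lambda$
are both projective, over $N_\lambda/Q$ and $N'_\lambda/Q$ respectively.
For such a pair, the module
\[
E_\lambda=(\hL_\lambda^*\otimes\hL'_\lambda){\uparrow}_{D_\lambda}^{D_Q}
\]
is simple by Clifford theory.
Let $Y_\lambda$ be its projective cover as a $k[D_Q/\Delta Q]$-module.
Let $M_{Q,\lambda}$ be the indecomposable $p$-permutation $k[G\times G']$-module
with vertex $\Delta Q$ and $M_{Q,\lambda}(\Delta Q)\cong Y_\lambda$.
It depends only on the $\cF$-conjugacy class of $(Q,\lambda)$.
We define
\[
M=\bigoplus M_{Q,\lambda},
\]
with one summand for each $\cF$-conjugacy class of projective pairs.
Since $\Br_Q(u)Y_\lambda\Br_Q(u')\neq0$, we have $M=uMu'$.
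Interchanging $G$ and $G'$ replaces $M$ by $M^*$,
so every statement proved for $F$ has a counterpart for $F^*$.

\begin{lemma}\label{split}
For $Q\leq P$ we can write $M(\Delta Q)=W_0\oplus W_1$, where
$W_0$ has no nonzero projective $k[D_Q/\Delta Q]$-summand and, for $\lambda\in\Lambda_Q$,
\[
F_{W_1}(\hL_\lambda)\cong
\begin{cases}\hL'_\lambda&\text{if $(Q,\lambda)$ is projective,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
By Lemma \ref{pperm} (ii), we may take $W_1=\bigoplus Y_\mu$,
where $\mu$ runs over the $A_Q$-orbits with $(Q,\mu)$ projective.
Fix such a $\mu$, and put $Z=Z(Q)$ and $K=\Delta Q\,(Z\times1)$.
We have $\End_{C}(\hL_\mu)=k$,
so Higman's criterion shows that $|N_\mu:QC|$ is prime to $p$.
This is the index in $D_\mu/K$ of the normal subgroup $C/Z\times C'/Z$,
over which $L_\mu^*\otimes L'_\mu$ is projective.
Hence $E_\mu$ is projective over $D_Q/K$.
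Since $(Y_\mu)_{Z\times1}$ is the projective cover of $E_\mu$ over $D_Q/K$,
we obtain $(Y_\mu)_{Z\times1}\cong E_\mu$.

As $Z$ acts trivially on $\hL_\lambda$, it follows that
$F_{Y_\mu}(\hL_\lambda)\cong(\hL_\lambda\otimes E_\mu)_C$.
This is zero unless $\lambda$ is conjugate to $\mu$.
In that case $E_\mu\cong E_\lambda$, and we obtain
$(\hL_\lambda\otimes\hL_\lambda^*)_C\otimes\hL'_\lambda\cong\hL'_\lambda$.
\end{proof}

The main part of the proof is the next proposition.
Its statement includes the action of the normalizers,
which is what allows the induction to continue.

\begin{proposition}\label{induction}
For every $Q\leq P$, the following statements and their counterparts for $F_Q^*$ hold:
\begin{enumerate}
\item $F_Q(\hL_\lambda)\cong\hL'_\lambda$ as $kN'_\lambda$-modules for all $\lambda\in\Lambda_Q$.
\item $F_Q(X_\alpha)\cong X'_\alpha$ as $kN'_\alpha$-modules for all $\alpha\in T_\Omega(Q)$.
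\item $M(\Delta Q)$ induces a Morita equivalence between $B_Q$ and $B'_Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
We assume the proposition for all subgroups of $P$ of order greater than $|Q|$,
and write $F=F_Q$.

\medskip\noindent
\emph{Step 1. For every $\alpha\in T_\Omega(Q)$ we have
$F(X_\alpha)\sim X'_\alpha$ as $k[N'_\alpha/Q]$-modules.}

By Lemma \ref{pperm} (iii), it is enough to compare the Brauer constructions at $R/Q$
for each $p$-subgroup $R$ with $Q<R\leq N'_\alpha$.
Choose $g'\in G'$ with $R^{g'}\leq P$,
and choose $g\in G$ inducing the same map on $Q$.
Conjugating by $(g,g')$ and using (a), we may assume that $R\leq P$.

Let $I$ be the fibre of $T_\Omega(R)\to T_\Omega(Q)$ over $\alpha$.
Then
\[
X_\alpha(R/Q)=\bigoplus_{\beta\in I}X_\beta,\qquad
X'_\alpha(R/Q)=\bigoplus_{\beta\in I}X'_\beta.
\]
By (a), the groups $N_{N_\alpha}(R)$ and $N_{N'_\alpha}(R)$ permute the summands
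through the same action of the same subgroup of $A_R$.
Thus each module is a sum, over the orbits on $I$,
of modules induced from the stabilizers.
Since $F_R$ commutes with induction, (ii) for $R$ gives
$F_R(X_\alpha(R/Q))\cong X'_\alpha(R/Q)$.
Lemma \ref{local} completes this step.

\medskip
We can therefore write
\begin{equation}\label{error}
F(X_\alpha)\oplus\Pi_1\cong X'_\alpha\oplus\Pi_2,
\end{equation}
where $\Pi_1$ and $\Pi_2$ are projective $k[N'_\alpha/Q]$-modules
with no common nonzero summand.
By the Krull--Schmidt theorem, $\Pi_1$ is a summand of $X'_\alpha$
and $\Pi_2$ is a summand of $F(X_\alpha)$.

Let $(\ast_t)$ be the assertion that $F(\hL_\mu)\cong\hL'_\mu$ and $F(X_\mu)\cong X'_\mu$,
together with their counterparts for $F^*$,
hold for all $\mu\in\Lambda_Q$ with $\hgt(\mu)<t$.
The assertion $(\ast_0)$ is empty.

\medskip\noindent
\emph{Step 2. If $(\ast_t)$ holds, then for every $\alpha$
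neither $\Pi_1$ nor $\Pi_2$ has a simple quotient that is an $\cS'_t$-module.}

Put $H=N_\alpha$.
Let $\hgt(\mu)<t$, put $H_1=H\cap N_\mu$,
and let $\theta$ be a simple module for $H_1/QC\cong H'_1/QC'$.
Define
\[
Y=(X_\mu\otimes\theta){\uparrow}_{H_1}^{H},\qquad
Y'=(X'_\mu\otimes\theta){\uparrow}_{H'_1}^{H'},\qquad
S'=(\hL'_\mu\otimes\theta){\uparrow}_{H'_1}^{H'}.
\]
By Clifford theory, the modules $S'$ are simple,
and every simple $k[H'/Q]$-module that is an $\cS'_t$-module has this form.
The module $Y'$ has $S'$ once as a composition factor,
and its other composition factors are $\cS'_{\hgt(\mu)}$-modules.

By $(\ast_t)$ we have $F^*(Y')\cong Y$. Hence
\[
\Hom_{H'}(F(X_\alpha),Y')\cong\Hom_H(X_\alpha,Y)
\cong\bigl(\Hom_C(X_\alpha,X_\mu)\otimes\theta\bigr)^{H_1/C}.
\]
Here $\Hom_C(X_\alpha,X_\mu)$ is the permutation module
on the fibre of $T_{\Omega\times\Omega}(Q)$ over $(\alpha,\mu)$.
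By (a), it is isomorphic to $\Hom_{C'}(X'_\alpha,X'_\mu)$
as a module for $H_1/C\cong H'_1/C'$.
Therefore
\[
\dim\Hom_{H'}(F(X_\alpha),Y')=\dim\Hom_{H'}(X'_\alpha,Y').
\]
Now \eqref{error} gives $\dim\Hom_{H'}(\Pi_1,Y')=\dim\Hom_{H'}(\Pi_2,Y')$.
Both sides are additive on the composition factors of $Y'$.
By induction on $\hgt(\mu)$, we obtain
$\dim\Hom_{H'}(\Pi_1,S')=\dim\Hom_{H'}(\Pi_2,S')$ for every $S'$ as above.
These numbers are zero, because $\Pi_1$ and $\Pi_2$ have no common summand.

\medskip\noindent
\emph{Step 3. The assertion $(\ast_t)$ implies $(\ast_{t+1})$.}

Let $\hgt(\lambda)=t$, and consider \eqref{error} for $\alpha=\lambda$.
Write $M(\Delta Q)=W_0\oplus W_1$ as in Lemma \ref{split}.

Suppose first that $(Q,\lambda)$ is projective.
Then $F_{W_0}(\hL_\lambda)$ is projective, so it is zero by Lemma \ref{noproj}.
Hence $F(\hL_\lambda)\cong\hL'_\lambda$.
A projective composition factor splits off, so
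$X_\lambda\cong\hL_\lambda\oplus V$ and $X'_\lambda\cong\hL'_\lambda\oplus V'$,
where $V$ is an $\cS_t$-module and $V'$ is an $\cS'_t$-module.
Cancelling $\hL'_\lambda$ in \eqref{error},
we see that $\Pi_1$ is a summand of $V'$ and $\Pi_2$ is a summand of $F(V)$.
Both are $\cS'_t$-modules, so both vanish by Step 2.
The argument for $F^*$ is the same.

Now suppose that $(Q,\lambda)$ is not projective.
By symmetry, we may assume that $\hL'_\lambda$ is not projective.
An indecomposable summand of $\Pi_1$ is a summand of $X'_\lambda$,
so by Step 2 its top is $\hL'_\lambda$.
Its socle is then also $\hL'_\lambda$.
Since $\hL'_\lambda$ occurs only once in $X'_\lambda$,
the summand would be $\hL'_\lambda$ itself, which is not projective.
Hence $\Pi_1=0$.
By $(\ast_t)$, Lemma \ref{strip} applies to $\cS_t$ and $\cS'_t$, and gives
\[
F(\hL_\lambda)=F(h_t(X_\lambda))\cong h_t(F(X_\lambda))
\cong\hL'_\lambda\oplus h_t(\Pi_2).
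\]
On the other hand, $F(\hL_\lambda)=F_{W_0}(\hL_\lambda)$
has no nonzero projective summand by Lemma \ref{noproj}.
It is therefore indecomposable by Lemma \ref{stable}.
Thus $F(\hL_\lambda)\cong\hL'_\lambda$ and $h_t(\Pi_2)=0$.
So $\Pi_2$ is an $\cS'_t$-module, and it vanishes by Step 2.
Finally, $\hL_\lambda$ is not projective, since $F$ preserves projective modules.
Hence the same argument applies to $F^*$.

\medskip\noindent
\emph{Step 4. Conclusion.}

By Step 3, $(\ast_t)$ holds for all $t$, which gives (i).
For large $t$, Step 2 shows that $\Pi_1=\Pi_2=0$ for every $\alpha$, which gives (ii).
The functors $F$ and $F^*$ exchange the simple $B_Q$-modules and the simple $B'_Q$-modules.
On a simple module, the unit and the counit of the adjunction
are nonzero maps between simple modules, and hence isomorphisms.
By exactness they are isomorphisms on all modules. This proves (iii).
\end{proof}

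\begin{proof}[Proof of Theorem \ref{criterion}]
In view of Proposition \ref{induction}, only the last sentence remains to be proved.
Since $\Omega$ is nonempty, $u$ includes the principal block, and so $\Lambda_P$ is nonempty.
Let $\lambda\in\Lambda_P$ have minimal height.
Then $X_\lambda$ and $X'_\lambda$ are simple permutation modules,
so $\hL_\lambda$ and $\hL'_\lambda$ are trivial.
In particular, $N_\lambda=N_P$.
As $N_P/P$ and $N'_P/P$ are $p'$-groups, the pair $(P,\lambda)$ is projective,
and $Y_\lambda$ is the projective cover of the trivial module.
Hence $M_{P,\lambda}=S(G\times G',\Delta P)$.

Since $M$ induces a Morita equivalence, it has one indecomposable summand for each block,
and the Scott module is the summand for the principal blocks.
By Brauer's third main theorem, its Brauer construction at $\Delta Q$
is the part of $M(\Delta Q)$ belonging to the principal blocks of $C_Q$ and $C'_Q$.
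This part induces a Morita equivalence between two blocks,
so it is indecomposable over $C_Q\times C'_Q$.
The Brauer construction vanishes at subgroups that are not conjugate into $\Delta P$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

A block of $GL_m(r)$, where $p\nmid r$, is \emph{unipotent}
if it contains a constituent of the permutation character on complete flags.
A unipotent block of a direct product of such groups
is a tensor product of unipotent blocks of the factors.
We use two known results.

\begin{lemma}\label{known}
Let $r$ be a prime power prime to $p$.
\begin{enumerate}
\item \textnormal{(see \cite[Section 16]{Ja} and \cite{GH})}
The simple modules $L(\lambda)$ in the unipotent blocks of $kGL_m(r)$
are indexed by the partitions $\lambda$ of $m$.
The permutation module on the flags of type $\lambda$ has $L(\lambda)$ once as a composition factor.
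Its other composition factors are modules $L(\mu)$ with $\mu$ strictly dominating $\lambda$.
\item \textnormal{(see \cite[Theorem 4.14]{BDR}, and \cite{BM} for cyclic $Q$)}
Let $u$ be the sum of the unipotent block idempotents of $kGL_m(r)$, and $Q$ a $p$-subgroup.
Then $\Br_Q(u)$ is the sum of the unipotent block idempotents of the centralizer of $Q$,
which is a direct product of general linear groups.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Identify the roots of unity of $p$-power order
in $\overline{\mathbb{F}}_q$ and $\overline{\mathbb{F}}_{q'}$ with those in $\mathbb{C}$.
For a $p$-group $Q$, the $\mathbb{F}_qQ$-modules are semisimple
and are determined by their Brauer characters.
The simple ones correspond to the orbits on $\mathrm{Irr}(Q)$
of the map $\chi\mapsto(x\mapsto\chi(x^q))$.
An orbit of length $d$ gives a simple module whose character is the orbit sum
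and whose endomorphism ring is $\mathbb{F}_{q^d}$.
By hypothesis, $q$ and $q'$ generate the same subgroup of $(\mathbb{Z}/p^j)^\times$ for every $j$.
Hence the orbits are the same for $q$ and $q'$.
We call the characters of $\mathbb{F}_qQ$-modules, including zero, \emph{admissible}.

Let $P$ be a Sylow $p$-subgroup of $G=GL(V)$,
and let $\nu$ be the character of $P$ on $V=\mathbb{F}_q^n$.
There is a faithful $\mathbb{F}_{q'}P$-module $V'$ with character $\nu$,
and this embeds $P$ in $G'=GL(V')$.
The integers $q^i-1$ and $q'^i-1$ have the same $p$-part for all $i$,
so $P$ is a Sylow $p$-subgroup of $G'$.
An injective homomorphism $\varphi:Q\to P$, where $Q\leq P$,
is induced by conjugation in $G$ exactly when $\nu\circ\varphi=\nu|_Q$.
The same criterion holds for $G'$, so the fusion systems agree.

Let $\Omega$ be the set of chains of subspaces $0=V_0\leq V_1\leq\dots\leq V_n=V$,
with repetitions allowed, and define $\Omega'$ from $V'$ in the same way.
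Let $u$ and $u'$ be the sums of the unipotent block idempotents.
They act as the identity on $k\Omega$ and $k\Omega'$.
We check the hypotheses of Theorem \ref{criterion}.

(a) The elements of $\Omega^Q$ are the chains of $\mathbb{F}_qQ$-submodules.
By semisimplicity, two such chains are conjugate under $C_G(Q)$
exactly when their successive quotients have the same characters.
Hence $T_\Omega(Q)$ is the set of sequences $(\alpha_1,\dots,\alpha_n)$
of admissible characters with sum $\nu|_Q$.

Two chains $(V_i)$ and $(U_j)$ of submodules have a common splitting.
That is, $V=\bigoplus V_{ij}$, where $V_a$ is the sum of the $V_{ij}$ with $i\leq a$,
and $U_b$ is the sum of those with $j\leq b$.
On each homogeneous component of $V$ this is the usual statement for two flags in a vector space.
We have
\[
V_{ij}\cong(V_i\cap U_j)/(V_{i-1}\cap U_j+V_i\cap U_{j-1}).
\]
Hence $T_{\Omega\times\Omega}(Q)$ is the set of $n\times n$ matrices
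of admissible characters whose entries have sum $\nu|_Q$.
The two projections are given by the row sums and the column sums.
In both descriptions, a morphism $\varphi$ of $\cF$ acts by composing characters with $\varphi$.
The same descriptions hold for $\Omega'$, which proves (a).

(b) Write $\nu|_Q=\sum_\iota m_\iota\iota$,
where the $\iota$ are distinct orbit sums, of lengths $d_\iota$. Then
\[
C_G(Q)\cong\prod_\iota GL_{m_\iota}(q^{d_\iota}),\qquad
C_{G'}(Q)\cong\prod_\iota GL_{m_\iota}(q'^{d_\iota}).
\]
An element $\alpha$ of $T_\Omega(Q)$ is given by a composition
$(\alpha^\iota_1,\dots,\alpha^\iota_n)$ of $m_\iota$ for each $\iota$,
where $\alpha_j=\sum_\iota\alpha_j^\iota\iota$.
The module $X_\alpha$ is the outer tensor product of the permutation modules
on the flags of these types.
Let $\Lambda_Q$ consist of those $\lambda$ for which every composition is weakly decreasing,
and put
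\[
\hgt(\lambda)=\sum_\iota\sum_j(j-1)\lambda^\iota_j .
\]
These data are preserved by the isomorphisms in $\cF$.
Since $m_\iota\leq n$, every family of partitions of the $m_\iota$ occurs exactly once.
Replacing a partition by one that strictly dominates it lowers the height.
Hence (b) follows from Lemma \ref{known}.

Theorem \ref{criterion} with $Q=1$ now gives (i), and its last sentence gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, (i) implies (ii).
As recalled in Section 2, (ii) implies (iii).
To see that (iii) implies (i), we recover the closed subgroup from the fusion system $\cF$ on $P$.

Let $p$ be odd, let $e$ be the order of $q$ modulo $p$,
and let $p^a$ be the $p$-part of $q^e-1$.
Every element $x\in P$ of order $p$ is conjugate to $x^q$,
so $e$ divides $|\mathrm{Aut}_\cF(\langle x\rangle)|$.
Equality holds when $V$ has just one nontrivial composition factor for $\langle x\rangle$,
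and such elements exist.
Thus $\cF$ determines $e$.
It then determines $a$, because $|P|=p^{aw}(w!)_p$ with $w=\lfloor n/e\rfloor\geq1$.

Let $p=2$.
If $q\equiv-1\pmod4$, every element of order $4$ is conjugate to its inverse.
If $q\equiv1\pmod 4$, this fails for a scalar matrix of order $4$.
Thus $\cF$ determines the sign $\varepsilon$ with $q\equiv\varepsilon\pmod4$.
For $n\geq2$ and fixed $\varepsilon$,
the order of $P$ is a strictly increasing function of the $2$-part of $q-\varepsilon$.
This proves (i) in both cases.

Now assume (i).
Let $B$ and $B'$ be the principal blocks of $G$ and $G'$,
and put $M=S(G\times G',\Delta P)$.
Let $G_0\unlhd G$ and $G'_0\unlhd G'$ consist of the elements whose determinant has $p'$-order.
The determinant on $P$ depends only on $\nu$.
Hence $P_0=P\cap G_0=P\cap G_0'$, and $G/G_0\cong P/P_0\cong G'/G_0'$.
The subgroup $D=(G_0\times G'_0)\Delta P$ is normal of $p$-power index in $G\times G'$.
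By Green's indecomposability theorem, $M\cong M_0{\uparrow}_D^{G\times G'}$
for a $p$-permutation $kD$-module $M_0$.
Thus $M$ is a $P/P_0$-graded bimodule with identity component $M_0$.
The algebras $B$ and $B'$ are strongly graded,
and their identity components are the principal blocks of $G_0$ and $G'_0$.
The isomorphisms $B\to\End_{B'}(M)$ and $B'\to\End_B(M)^{\mathrm{op}}$ respect the gradings.
Taking identity components shows that $M_0$ induces a Morita equivalence
between the principal blocks of $G_0$ and $G_0'$ (compare \cite{Ma}).

The determinant maps $C_G(P)$ onto $\mathbb{F}_q^\times$,
because norms between finite fields are surjective.
Hence $G_0=SL_n(q)\,C_{G_0}(P_0)$, and the index of $SL_n(q)$ in $G_0$ is prime to $p$.
By the theorem of Alperin and Dade (see \cite[Section 2.2]{KL}),
the principal block of $G_0$, viewed as a bimodule,
induces a splendid Morita equivalence with the principal block of $SL_n(q)$.
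The same holds for $G'_0$, which proves the assertion for $SL_n$.

Finally, the scalar elements of $P$ are the same in $G$ and $G'$, since $\nu$ detects them.
Let $Z$ be the Sylow $p$-subgroup of the centre of $GL_n(q)$ or of $SL_n(q)$.
In either case $\Delta Z$ acts trivially on the bimodule constructed above.
Applying $-\otimes_{kZ}k$ therefore gives a splendid Morita equivalence
between the principal blocks of the quotients by $Z$.
Central $p'$-subgroups act trivially on principal blocks,
so this proves the assertions for $PGL_n$ and $PSL_n$.
\end{proof}

\section{Examples}

First let $p=3$, $G=GL_6(2)$ and $G'=GL_6(5)$.
Both $2$ and $5$ generate $\mathbb{Z}_3^\times$ topologically,
and the common Sylow $3$-subgroup is $P\cong C_3\wr C_3$.
By \cite{FS}, each group has two unipotent blocks.
These are the principal block, with ten simple modules,
and a block of defect zero labelled by $(3,2,1)$.
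The bimodule of Theorem \ref{main} is therefore
\[
M\cong S(G\times G',\Delta P)\oplus\bigl(L(3,2,1)^*\otimes L'(3,2,1)\bigr).
\]
The Borel subgroups have order prime to $3$,
so the permutation modules on complete flags are projective.
Step 1 of Proposition \ref{induction} says nothing about them,
and it is the orbit count in Step 2 that determines their images.
The same conclusion holds with $GL_6(q')$ in place of $G'$
for every prime power $q'\equiv2$ or $5\pmod 9$.
By Corollary \ref{cor}, it fails for every other $q'$ prime to $3$.

Theorem \ref{criterion} also applies to two groups of different kinds.
Suppose that $n<p$ and that the $p$-part $p^a$ of $q-1$ is greater than $1$.
Let $G=GL_n(q)$ and $G'=C_{p^a}\wr S_n$.
The base group $P$ of $G'$ is the Sylow $p$-subgroup of the diagonal torus of $G$,
and $S_n$ controls the fusion in both groups.
Take $\Omega$ and $u$ as in Section 5.
Let $u'=1$, and let $\Omega'$ be the set of chains
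$\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_n=\{1,\dots,n\}$.

For $Q\leq P$ we have $C_{G'}(Q)=P\rtimes\prod_\iota S_{m_\iota}$.
Attach to each subset of $\{1,\dots,n\}$
the sum of the corresponding coordinate characters of $Q$.
Applied to the sets $I_j\setminus I_{j-1}$ and to their intersections for two chains,
this identifies $T_{\Omega'}$ and $T_{\Omega'\times\Omega'}$
with the functors described in Section 5.
Since $n<p$, the algebras $kS_{m_\iota}$ are semisimple,
and condition (b) for $G'$ is Young's rule.
Hence $S(G\times G',\Delta P)$ induces a Morita equivalence
between the principal block of $GL_n(q)$ and $k[C_{p^a}\wr S_n]$.
This recovers the case of $GL_n(q)$ of Puig's theorem \cite{Pu90}.

\end{document}
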